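\documentclass[11pt]{amsart}
\usepackage{palatino,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{theorem2}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\tb{\mathit{tb}}
\def\rot{\mathit{rot}}
\def\slk{\mathit{sl}}
\def\SL{\mathit{SL}}
\def\EH{\mathit{EH}}
\def\SFH{\mathit{SFH}}
\def\HF{\widehat{\mathit{HF}}}
\def\std{\xi_{\mathrm{std}}}

\title{Tight splittings and the sharp Bennequin bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a link in $S^3$ is strongly quasipositive if and only if it has a transverse representative attaining the Bennequin bound. More generally, a Seifert surface which misses the bound by $2\delta$ can be braided with at most $2\delta$ negative bands. What keeps a sharp convex Seifert surface off the page of an open book is a collection of negative annuli. We remove each of these by changing the dividing set on a compressing disc of a tight solid torus. This alters the contact structure, but a relation in sutured Floer homology shows that tightness can be preserved. Refining a tight Heegaard splitting then produces the open book. Finally, we show that the corresponding statement for a fixed transverse link is false.
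\end{abstract}

\maketitle

\section{Introduction}

This paper identifies the links for which Bennequin's inequality is an equality: they are exactly the strongly quasipositive links. The argument uses convex surface theory, together with a single linear relation among Heegaard Floer contact invariants.

Bennequin showed that a transverse link $T$ in $(S^3,\std)$ satisfies $\slk(T)\le-\chi(\Sigma)$ for every Seifert surface $\Sigma$ \cite{Be}. For an oriented link type $L$, write $\SL(L)$ for the largest self-linking number of a transverse representative and $\chi(L)$ for the largest Euler characteristic of a Seifert surface, so that $\SL(L)\le-\chi(L)$. Following Rudolph, a surface is \emph{quasipositive} if it can be built from parallel discs and positively half-twisted bands, and the boundary of such a surface is \emph{strongly quasipositive} \cite{Ru1}. These links visibly attain the bound. The converse is a well known conjecture; see \cite{IK,HIK,FLL} for statements and history. It holds for fibred links by work of Hedden and of Etnyre--Van Horn-Morris \cite{He,EV}. Ito--Kawamuro proved it for braids satisfying a twisting hypothesis \cite{IK}, and Feller--Lewark--Lobb proved it for knots whose genus is realised by Seifert's algorithm \cite{FLL}. We prove it in general.

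\begin{theorem2}\label{thm:main}
A link $L\subset S^3$ is strongly quasipositive if and only if $\SL(L)=-\chi(L)$. Moreover, if a transverse link $T$ bounds a Seifert surface $\Sigma$ with $\slk(T)=-\chi(\Sigma)$, then $\Sigma$ is quasipositive.
\end{theorem2}

The method also applies when the bound is not attained. The \emph{defect} of $L$ is $\delta(L)=\frac12(-\chi(L)-\SL(L))$. Let $m(L)$ be the least number of negative bands in a braided Seifert surface for $L$ with Euler characteristic $\chi(L)$. Ito--Kawamuro conjecture that the defect counts negative bands, which for link types means $m(L)=\delta(L)$ \cite{IK,HIK}. As far as we know, no general upper bound for $m$ in terms of $\delta$ was available. We obtain one, although it falls short of equality by a factor of two.

\begin{theorem2}\label{thm:defect}
Every link $L\subset S^3$ satisfies $\delta(L)\le m(L)\le 2\delta(L)$.
\end{theorem2}

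Our main step resembles a move in the work of Licata--V\'ertesi on tight Heegaard splittings \cite{LV}. They record a tight handlebody by the dividing sets on its convex compressing discs, and their \emph{refinement} procedure turns any splitting into tight handlebodies into an open book. One of their moves pushes a compressing disc across a bypass. This rotates three parallel dividing arcs and leaves the contact structure alone. Here we perform the same rotation on a disc where no bypass exists, so that the contact structure changes.

We apply this step to a solid torus around a negative annulus in a convex Seifert surface. Such annuli were identified as the obstruction to quasipositivity in \cite{EV}, where they are removed by isotopy in the fibred case. There are two ways to rotate the three arcs, and both make the annulus disappear. Either one may produce an overtwisted structure, but a relation due to Honda--Kazez--Mati\'c \cite{HKM2} shows that they cannot both kill the contact invariant $c(\xi)$. Since $S^3$ has only one tight contact structure, nothing has been lost. In other manifolds the argument gives the following.

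\begin{theorem2}\label{thm:general}
Let $(Y,\xi)$ be a closed contact $3$--manifold with $c(\xi)\neq0$. Let $\Sigma$ be a Seifert surface for a transverse link $T$, and set $\delta=\frac12(-\chi(\Sigma)-\slk(T,\Sigma))$. Then $Y$ has an open book with the following properties:
\begin{enumerate}
\item the supported contact structure $\xi'$ is homotopic to $\xi$ as a plane field, and $c(\xi')\neq0$;
\item up to isotopy, $\Sigma$ is obtained from a $\pi_1$-injective subsurface of a page by adding a full twist to each of at most $2\delta$ bands.
\end{enumerate}
In particular, if $\delta=0$, then $\Sigma$ is isotopic to a subsurface of a page.
\end{theorem2}

Changing the contact structure forgets the transverse isotopy class of $T$. The conjecture is also stated in a stronger form which retains this class \cite{IK,Ha}, and we show that this form fails.

\begin{theorem2}\label{thm:transverse}
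There is a transverse link in $(S^3,\std)$ which attains the Bennequin bound but is not transversely isotopic to the closure of a strongly quasipositive braid.
\end{theorem2}

\subsection{Reading guide and open questions}
Section~\ref{sec:background} collects the results we quote. Readers who know convex surface theory will need only the formula in Lemma~\ref{lem:defect} and the notation of Section~\ref{sec:inv}. The central argument is in Section~\ref{sec:rotate}, where we remove negative annuli. Section~\ref{sec:split} builds an open book from the resulting surface, and Section~\ref{sec:proofs} deduces Theorems~\ref{thm:main} and~\ref{thm:defect}, with some corollaries. The example for Theorem~\ref{thm:transverse} occupies Section~\ref{sec:transverse}, which depends only on the background.

The factor of two in Theorem~\ref{thm:defect} comes from negative regions in the interior of $\Sigma$ which are not annuli. Our move does not remove these.

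\begin{question}
Is there a link with $\delta(L)=1$ and $m(L)=2$?
\end{question}

\begin{question}
Does Theorem~\ref{thm:general} remain true when both non-vanishing conditions are replaced by tightness?
\end{question}

The link in Theorem~\ref{thm:transverse} has six components.

\begin{question}
Is there a transverse knot with the same property?
\end{question}

\section{Background}\label{sec:background}

This section fixes conventions and states the tools used later. Contact structures are positive and cooriented, and Floer homology has coefficients in $\mathbb F_2$. A Seifert surface is compact and oriented. It may be disconnected, but it has no closed components.

\subsection{Braided surfaces and ribbons}
A \emph{braided surface} in $S^3$ consists of $n$ parallel discs transverse to the braid axis, joined by half-twisted bands placed at distinct angles around the axis. If there are $k_+$ positive and $k_-$ negative bands, then the boundary is a closed braid and
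\begin{equation}\label{eq:braid}
\chi=n-k_+-k_-,\qquad \slk=k_+-k_--n=-\chi-2k_-.
\end{equation}
A surface is quasipositive if it is isotopic to a braided surface with $k_-=0$. Rudolph proved that a plumbing of positive Hopf bands is quasipositive \cite{Ru3}, and that a $\pi_1$-injective subsurface of a quasipositive surface is quasipositive \cite{Ru1}.

The \emph{ribbon} of a Legendrian graph $\Lambda$ is a thin surface with spine $\Lambda$ which is positively tangent to $\xi$ along $\Lambda$ and has transverse boundary. We allow bivalent and isolated vertices. The boundary of a ribbon $S$ has self-linking number $-\chi(S)$. A standard neighbourhood of $\Lambda$ has convex boundary, and its positive region is a copy of $S$.

\begin{theorem}[\cite{BI,Ha}]\label{thm:ribbon}
In $(S^3,\std)$ the following hold.
\begin{enumerate}
\item The ribbon of a Legendrian graph is isotopic to a braided surface with positive bands. The isotopy may be chosen to take the cocore of each edge to the cocore of a band.
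\item The closure of a strongly quasipositive braid is transversely isotopic to the boundary of a ribbon.
\end{enumerate}
\end{theorem}

The statement about cocores is read off from the construction in \cite{BI}. There the graph is moved to a fence diagram, whose horizontal segments become the discs and whose vertical segments become the bands. If an edge contains no vertical segment, one splits a disc along the cocore of that edge and rejoins the two halves by a positive band.

\subsection{Convex Seifert surfaces}
We use the standard theory of convex surfaces with Legendrian boundary: Giroux's Flexibility Theorem and Criterion, and the Legendrian Realisation Principle \cite{Gi1,Ka2,Ho}. We write $\Gamma$ for the dividing set and $R_\pm$ for the closures of the positive and negative regions. Recall that $\Gamma$ \emph{divides} a foliation if the foliation is directed by a vector field which expands area on $R_+$, contracts area on $R_-$, and exits $R_+$ transversely along $\Gamma$. A surface is convex exactly when its characteristic foliation is divided by some $\Gamma$.

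\begin{definition}
A \emph{convex Seifert surface} is a Seifert surface $\Sigma$ which is convex with Legendrian boundary, and each of whose boundary components meets $\Gamma$. For a component $Q$ of $R_-$, let $k_Q$ be the number of arc components of $\Gamma$ in $\partial Q$. Set
\[\delta_Q=k_Q-\chi(Q),\qquad \delta(\Sigma)=\sum_Q\delta_Q.\]
We call $Q$ \emph{interior} if $k_Q=0$. A \emph{negative annulus} is an interior component of $R_-$ which is an annulus.
\end{definition}

\begin{lemma}\label{lem:defect}
Let $\Sigma$ be a Seifert surface for a transverse link $T$ in a tight contact manifold. Then $\Sigma$ is isotopic to a convex Seifert surface with
\[\delta(\Sigma)=\tfrac12\big(-\chi(\Sigma)-\slk(T,\Sigma)\big).\]
On any convex Seifert surface in a tight manifold, every $\delta_Q$ is non-negative, and an interior component with $\delta_Q=0$ is a negative annulus.
\end{lemma}

\begin{proof}
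Choose a Legendrian link whose positive transverse push-off is $T$. Negative stabilisation preserves the push-off, so we may assume that every component has negative twisting relative to $\Sigma$. Then $\Sigma$ can be made convex with this boundary. If $\Gamma$ has $n$ arc components, then
\[\tb=-n,\qquad \rot=\chi(R_+)-\chi(R_-),\qquad \chi(\Sigma)=\chi(R_+)+\chi(R_-)-n;\]
see \cite{Ka2}. Since $\slk=\tb-\rot$, we get $-\chi(\Sigma)-\slk=2(n-\chi(R_-))$. Each arc borders exactly one negative component, so this equals $2\delta(\Sigma)$.

If $k_Q\ge1$, then $\delta_Q\ge0$ because $\chi(Q)\le1$. An interior component is not a disc, by Giroux's Criterion, and the remaining claims follow.
\end{proof}

We will need to prescribe, and later replace, the foliation on an annulus.

\begin{lemma}\label{lem:patch}
Let $B$ be an annulus in the interior of a convex Seifert surface $\Sigma$. Suppose that $\partial B$ lies in the interior of $R_+$ and that $\Gamma\cap B$ consists of copies of the core.
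\begin{enumerate}
\item Suppose every component of $R_+\setminus B$ meets $\Gamma$. Then any foliation of $B$ which is divided by $\Gamma\cap B$ and exits transversely along $\partial B$ becomes the characteristic foliation of $B$ after a convex isotopy of $\Sigma$.
\item Suppose the characteristic foliation exits $B$ transversely. Replace it on $B$ by a foliation which agrees with it near $\partial B$ and is divided by a multicurve $\Gamma'$, with $\partial B$ in the positive region. Then the new foliation of $\Sigma$ is divided by $(\Gamma\setminus B)\cup\Gamma'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first part is the construction that proves the Legendrian Realisation Principle \cite{Ho}. Each component of $R_+\setminus B$ has an exit along $\Gamma$, so it carries an expanding field which enters along $\partial B$. This extends the given foliation to one divided by $\Gamma$, and the Flexibility Theorem realises it.

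For the second part, fix an area form and multiply the directing field on $B$ by a small constant. In a collar of $\partial B$, interpolate to the old field using a positive factor which increases along the flow. The divergence stays positive on the collar.
\end{proof}

\subsection{Invariant contact structures}\label{sec:inv}
Consider a circle bundle over a surface $F$, with a contact structure invariant under the circle action. Locally it is the kernel of $\beta+u\,d\theta$, where $\beta$ is a $1$--form and $u$ is a function on $F$. The multicurve $K=\{u=0\}$ is the dividing set of any local section, and the sign of $u$ labels its complementary regions. The following facts are due to Lutz and Giroux \cite{Lu,Gi2}.

\begin{theorem}\label{thm:inv}
Let $K\subset F$ be a multicurve separating $F$ into positive and negative regions, each of which meets $K$.
\begin{enumerate}
\item An invariant contact structure given near $\partial F$ and compatible with $K$ extends to an invariant contact structure with dividing set $K$.
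\item If $F$ is closed, any two invariant contact structures with dividing set $K$ and the same signs are isotopic.
\end{enumerate}
\end{theorem}

\begin{example}\label{ex:hopf}
The form $r_1^2d\theta_1+r_2^2d\theta_2$ on $S^3\subset\mathbb C^2$ is invariant under the action $(z_1,z_2)\mapsto(e^{i\theta}z_1,e^{-i\theta}z_2)$, with $u=r_1^2-r_2^2$. Thus $\std$ is invariant for a Hopf fibration $\pi\colon S^3\to S^2$, and its dividing set is the equator.
\end{example}

Let $\gamma\subset F$ be an arc transverse to $K$, with parameter $s$. On the vertical annulus $\gamma\times S^1$ the contact form restricts to $b(s)\,ds+u(s)\,d\theta$, so the characteristic foliation is directed by
\begin{equation}\label{eq:vertical}
u(s)\,\partial_s-b(s)\,\partial_\theta .
\end{equation}
We always perturb $\gamma$ so that $b\neq0$ on $\gamma\cap K$. The foliation is then non-singular, with one closed leaf over each point of $\gamma\cap K$. This leaf is repelling if $u'>0$ and attracting if $u'<0$. The foliation is divided by circles, one between each pair of consecutive closed leaves.

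Suppose that $u$ is negative at the start of $\gamma$ and positive at its end. Then the foliation exits along both boundary components. If $\gamma$ crosses $K$ once, the whole annulus is positive. If $\gamma$ crosses $K$ three times, it consists of a negative annulus between two positive collars.

\subsection{Contact invariants}
The invariant $c(\xi)\in\HF(-Y)$ of Ozsv\'ath--Szab\'o vanishes for overtwisted structures and is non-zero for $(S^3,\std)$ \cite{OS}. A contact structure $\zeta$ on a manifold $N$ with convex boundary has an invariant $\EH(\zeta)\in\SFH(-N,-\Gamma)$, which lies in the summand given by the relative $\mathrm{Spin}^c$ structure of $\zeta$ \cite{HKM1}. We use the following case of the gluing theorem, obtained by deleting a Darboux ball from $Y\setminus N$.

\begin{theorem}[{\cite[Theorem 1.1]{HKM2}; see also \cite{JZ}}]\label{thm:glue}
Let $N$ be a solid torus in a closed connected $3$--manifold $Y$. Let $\eta$ be a contact structure on the exterior of $N$, with convex boundary and dividing set $\Gamma$. There is a linear map
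\[\Phi_\eta\colon\SFH(-N,-\Gamma)\to\HF(-Y)\]
such that $\Phi_\eta(\EH(\zeta))=c(\zeta\cup\eta)$ for every contact structure $\zeta$ on $N$ extending $\eta$.
\end{theorem}

\section{Changing a compressing disc}\label{sec:rotate}

We first describe the move on a solid torus, and then use it to remove negative annuli from a convex Seifert surface.

\subsection{Three solid tori}
Label six points on the boundary of a disc $D$ cyclically by $1,\dots,6$. There are three ways to join them by parallel chords:
\[K_0=\{14,23,56\},\qquad K_1=\{25,34,61\},\qquad K_2=\{36,45,12\}.\]
Let $\zeta_0$ be an invariant contact structure on $N=D\times S^1$ with dividing set $K_0$. By \eqref{eq:vertical}, after a small perturbation of $\partial D$ the torus $\partial N$ is convex with six longitudinal dividing curves. By Theorem~\ref{thm:inv}, there are invariant contact structures $\zeta_1$ and $\zeta_2$ with dividing sets $K_1$ and $K_2$ which agree with $\zeta_0$ near $\partial N$.

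The three structures are homotopic as plane fields relative to $\partial N$. Indeed, an invariant plane field is described by a map $D\to S^2$, and two such maps with the same boundary values are homotopic when their relative Euler numbers on $D$ agree. Each $K_i$ has two positive and two negative regions, so these numbers do agree.

The next statement is the bypass relation of \cite[Section 7]{HKM2}. We include the short argument, since everything depends on it.

\begin{lemma}\label{lem:relation}
$\EH(\zeta_0)+\EH(\zeta_1)+\EH(\zeta_2)=0$.
\end{lemma}

\begin{proof}
The sutured Floer homology of a solid torus with six longitudinal sutures has $\mathrm{Spin}^c$ summands of dimensions $1,2,1$ \cite{Ju}. The three classes lie in a common summand, because the plane fields are homotopic. It is therefore enough to show that they are distinct and non-zero, as three such vectors in $\mathbb F_2^2$ sum to zero.

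Identify $N$ with the preimage of a disc under the fibration of Example~\ref{ex:hopf}. Over the complementary disc, extend the boundary germ to an invariant structure $\eta_j$ whose chords pair the six points as $K_j$ does. If $i\neq j$, then $\zeta_i\cup\eta_j$ has connected dividing set, so it is standard by Theorem~\ref{thm:inv}. If $i=j$, the dividing set consists of three circles, and Giroux's Criterion applied to a local section shows that the structure is overtwisted. Hence $\Phi_{\eta_j}(\EH(\zeta_i))$ vanishes exactly when $i=j$, which proves the claim.
\end{proof}

\begin{proposition}\label{prop:rotate}
Suppose that $(N,\zeta_0)$ is embedded in a closed contact manifold $(Y,\xi)$ with $c(\xi)\neq0$. For $i=1,2$, let $\xi_i$ be obtained by replacing $\zeta_0$ with $\zeta_i$. Both structures are homotopic to $\xi$, and at least one of them has non-zero contact invariant.
\end{proposition}

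\begin{proof}
The homotopy was constructed above. Applying Theorem~\ref{thm:glue} to Lemma~\ref{lem:relation} gives $c(\xi)=c(\xi_1)+c(\xi_2)$.
\end{proof}

\begin{remark}
The diagram $K_0$ changes to $K_1$ or $K_2$ exactly as the dividing set on a compressing disc changes under the interior bypass move of \cite[Section 5]{LV}. Here the $\zeta_i$ have distinct invariants, so no isotopy of $D$ in $N$ realises the change.
\end{remark}

\subsection{Removing negative annuli}
Call a negative annulus $A\subset\Sigma$ \emph{accessible} if every component of $R_+$ adjacent to $A$ has some point of $\Gamma\setminus\partial A$ in its boundary.

\begin{lemma}\label{lem:one}
Let $\Sigma$ be a convex Seifert surface in $(Y,\xi)$, where $c(\xi)\neq0$, and let $A$ be an accessible negative annulus. There is a contact structure $\xi'$ homotopic to $\xi$, with $c(\xi')\neq0$, for which $\Sigma$ is isotopic to a convex Seifert surface with dividing set $\Gamma\setminus\partial A$.
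\end{lemma}

\begin{proof}
Let $B$ be the union of $A$ and two thin collars in $R_+$. Since $A$ is accessible, every component of $R_+\setminus B$ meets $\Gamma$.

For a model, take the invariant structure $\ker(dz-p\,d\theta)$ on $\mathbb R^2\times S^1$ and an embedded arc $\gamma$ which crosses the dividing line $\{p=0\}$ three times. Orient $\gamma$ from the negative side to the positive side. By Lemma~\ref{lem:patch}(1), we may assume that the characteristic foliation on $B$ is that of $\gamma\times S^1$. The foliation determines the contact structure near the surface. Hence, after shortening $\gamma$ slightly, there is a thin rectangle $D$ around $\gamma$ and a contact embedding of $N=D\times S^1$ in $Y$ such that
\[\Sigma\cap N=\gamma\times S^1.\]
Here $\gamma$ is properly embedded in $D$, and the dividing set of $D$ consists of three parallel chords crossing $\gamma$. Label their endpoints so that this diagram is $K_0$. The ends of $\gamma$ then lie in the boundary arcs $(2,3)$ and $(5,6)$.

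By Proposition~\ref{prop:rotate}, there is an $i\in\{1,2\}$ with $c(\xi_i)\neq0$. Set $\xi'=\xi_i$. In $K_1$, the only chord separating the arc $(2,3)$ from the arc $(5,6)$ is $25$. In $K_2$, the only such chord is $36$. In either case there is an arc $\gamma'\subset D$ which agrees with $\gamma$ near its ends and crosses $K_i$ once.

Replace $\gamma\times S^1$ by $\gamma'\times S^1$. The two arcs are isotopic in $D$ relative to their ends, so the new surface is isotopic to $\Sigma$. Its characteristic foliation for $\xi'$ is unchanged outside $N$. Inside $N$, it has a single repelling closed leaf and exits along the boundary, by \eqref{eq:vertical}. Lemma~\ref{lem:patch}(2) shows that the new surface is convex with dividing set $\Gamma\setminus\partial A$.
\end{proof}

An annulus may fail to be accessible. We deal with this by first adding more annuli, using the folding operation of \cite{Ho}.

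\begin{proposition}\label{prop:all}
Let $\Sigma$ be a convex Seifert surface in $(Y,\xi)$, where $c(\xi)\neq0$. There is a contact structure $\xi'$ homotopic to $\xi$, with $c(\xi')\neq0$, for which $\Sigma$ is isotopic to a convex Seifert surface with no negative annuli and the same value of $\delta(\Sigma)$.
\end{proposition}

\begin{proof}
Call a component $P$ of $R_+$ a \emph{dead end} if $\partial P$ is a single closed dividing curve. Since $\xi$ is tight, a dead end is not a disc, so it contains a non-separating curve. An annular neighbourhood of this curve satisfies the hypothesis of Lemma~\ref{lem:patch}(1). We may therefore model it on a vertical annulus over an arc which crosses the dividing line once. Isotope this arc, within a thin neighbourhood and relative to its ends, so that it crosses three times. By Lemma~\ref{lem:patch}(2), this isotopy of $\Sigma$ adds a negative annulus along the curve. What remains of $P$ is connected and has three boundary components. Thus we may assume that there are no dead ends.

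Suppose that a negative annulus $A$ is adjacent to two different components $P$ and $P'$ of $R_+$. Neither is a dead end, and every component of $\partial\Sigma$ meets $\Gamma$, so $A$ is accessible. Remove it by Lemma~\ref{lem:one}. The new positive component $P\cup A\cup P'$ inherits a boundary component from each of $P$ and $P'$, so it is not a dead end. We repeat this until every negative annulus has the same positive component on both sides.

Now let $A$ be such an annulus, adjacent to $P$. If $A$ were not accessible, then $P\cup A$ would be a closed component of $\Sigma$. So $A$ can be removed, and every remaining negative annulus still has the same component on both sides. After finitely many steps none is left.

Each step only creates or deletes a component of $R_-$ with $\delta_Q=0$, so $\delta(\Sigma)$ does not change.
\end{proof}

\section{From spines to open books}\label{sec:split}

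Once the negative annuli are gone, $\Sigma$ has a Legendrian spine which rarely crosses $R_-$. We construct this spine and then place its ribbon on a page.

\subsection{Legendrian spines}

\begin{proposition}\label{prop:spine}
Let $\Sigma$ be a convex Seifert surface with no negative annuli in a tight contact manifold. After a convex isotopy, $\Sigma$ has a Legendrian spine $\Lambda$ such that $\Sigma$ is obtained, up to isotopy, from the ribbon of $\Lambda$ by raising the framing by one along each of at most $2\delta(\Sigma)$ edges.
\end{proposition}

\begin{proof}
Build each component $Q$ of $R_-$ by attaching handles to a collar of $Q\cap\Gamma$. If $Q$ meets $\partial\Sigma$, only $1$--handles are needed, and their number is $k_Q-\chi(Q)=\delta_Q$. If $Q$ is interior, we need $1-\chi(Q)=\delta_Q+1$ one-handles and a single $2$--handle. Let $q$ be the number of interior components. None of them is an annulus, so Lemma~\ref{lem:defect} gives $q\le\delta(\Sigma)$. The total number of $1$--handles is therefore
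\[\delta(\Sigma)+q\le2\delta(\Sigma).\]

Choose a spine for $R_+$ and extend the cores of these $1$--handles through $R_+$ until they meet it. The resulting graph has all its vertices in the interior of $R_+$. At most $2\delta(\Sigma)$ of its edges meet $\Gamma$, and each of those meets $\Gamma$ twice. Its complement in $\Sigma$ consists of a collar of $\partial\Sigma$ and $q$ open discs.

Every component of $\Sigma$ has boundary. So as long as a complementary disc remains, some edge separates a disc from the collar, and we delete that edge. After $q$ deletions we have a spine of $\Sigma$. Prune its univalent vertices and call the result $\Lambda$.

Each component of $\Sigma\setminus\Lambda$ contains a component of $\partial\Sigma$, and hence meets $\Gamma$. It follows that $\Lambda$ is non-isolating, and we Legendrian realise it. Its vertices become positive singular points, so the ribbon of $\Lambda$ agrees with $\Sigma$ there. Along an edge $e$, the twisting of $\xi$ relative to $\Sigma$ is $-\frac12|e\cap\Gamma|$. Thus the framing given by $\Sigma$ exceeds the ribbon framing by one on the edges which meet $\Gamma$, and equals it on all the others.
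\end{proof}

\subsection{Refinement}
We recall the terminology of \cite{LV}. A Heegaard splitting $Y=U\cup V$ is \emph{tight} if the splitting surface is convex and both handlebodies are tight. A \emph{product disc} is a compressing disc whose boundary meets the dividing set twice.

Given convex compressing disc systems for $U$ and $V$, one chooses Legendrian arcs on each disc which separate the components of its dividing set. A standard neighbourhood of each arc is transferred to the opposite handlebody as a contact $1$--handle. The result is the \emph{refinement} of the splitting. By \cite[Propositions 5.2 and 5.6]{LV}, it is induced by an open book supporting the contact structure, and the positive region of the new splitting surface is a page.

The following statement goes back to Giroux's construction of supporting open books \cite{Gi3}. Refinement gives a quick proof in the tight case.

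\begin{proposition}\label{prop:page}
Let $\Lambda$ be a Legendrian graph in a closed tight contact manifold. The ribbon of $\Lambda$ is isotopic to a $\pi_1$-injective subsurface of a page of a supporting open book.
\end{proposition}

\begin{proof}
Let $U_0$ be a standard neighbourhood of $\Lambda$. Choose arcs in its exterior such that adding them as $1$--handles gives one side $U$ of a Heegaard splitting $U\cup V$. Slide their endpoints onto the dividing set and make them Legendrian, so that the handles are contact handles. This splitting is tight, and $U$ has a system of product discs.

Refine the splitting using these discs for $U$ and any convex disc system for $V$. No arcs are needed on a product disc, so refinement only adds further contact $1$--handles to $U$. Each contact $1$--handle adds a band to the positive region. The page is therefore the ribbon of $\Lambda$ with bands attached.
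\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Since $c(\xi)\neq0$, the structure $\xi$ is tight. By Lemma~\ref{lem:defect}, we may take $\Sigma$ to be a convex Seifert surface with $\delta(\Sigma)=\delta$. Proposition~\ref{prop:all} provides $\xi'$, which is again tight, and removes the negative annuli. Now apply Propositions~\ref{prop:spine} and~\ref{prop:page} in $(Y,\xi')$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

We now specialise to $S^3$, where every tight contact structure is isotopic to $\std$ \cite{El}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $T$ bounds $\Sigma$ with $\slk(T)=-\chi(\Sigma)$. Since $c(\std)\neq0$, Theorem~\ref{thm:general} applies with $\delta=0$. It shows that $\Sigma$ is isotopic to a $\pi_1$-injective subsurface of a page $S$ of an open book supporting a tight contact structure.

This structure is isotopic to $\std$. By the Giroux Correspondence \cite{Gi3}, \cite[Theorem 6.1]{LV}, the page $S$ and the disc have a common positive stabilisation. That surface is a plumbing of positive Hopf bands, so it is quasipositive. It contains $\Sigma$ as a $\pi_1$-injective subsurface, so $\Sigma$ is quasipositive as well.

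If $\SL(L)=-\chi(L)$, apply this to a transverse representative of maximal self-linking number and a surface of maximal Euler characteristic. The converse follows from \eqref{eq:braid} and Bennequin's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:defect}]
The inequality $\delta(L)\le m(L)$ follows from \eqref{eq:braid}.

For the other inequality, choose $T$ with $\slk(T)=\SL(L)$ and a Seifert surface $\Sigma$ with $\chi(\Sigma)=\chi(L)$. Apply Lemma~\ref{lem:defect} and Propositions~\ref{prop:all} and~\ref{prop:spine}, and isotope the resulting tight structure to $\std$. We find that $\Sigma$ is obtained from a ribbon in $(S^3,\std)$ by raising the framing by one along $k\le2\delta(L)$ edges.

By Theorem~\ref{thm:ribbon}, we may braid this ribbon with positive bands so that each of these $k$ edges has the cocore of a band as its cocore. Reversing the half twist in a positive band keeps its core and raises its framing by one. Doing so in these $k$ bands exhibits $\Sigma$ as a braided surface with $k$ negative bands.
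\end{proof}

Theorem~\ref{thm:main} also settles some related questions about notions of positivity. Let $\chi_4(L)$ denote the largest Euler characteristic of a smooth oriented surface in $B^4$ with boundary $L$ and no closed components.

\begin{corollary}
The following hold for links in $S^3$.
\begin{enumerate}
\item Every Seifert surface of maximal Euler characteristic for a strongly quasipositive link is quasipositive.
\item A quasipositive link $L$ is strongly quasipositive if and only if $\chi(L)=\chi_4(L)$. For a knot, this says that the genus equals the slice genus.
\item A knot of genus $g$ with a Legendrian representative satisfying $\tb=2g-1$ is strongly quasipositive.
\end{enumerate}
\end{corollary}

\begin{proof}
In the first case, the closure of a strongly quasipositive braid attains the bound for each such surface. For the second, a quasipositive link satisfies $\SL(L)=-\chi_4(L)$ \cite{Ru2}, so the condition is equivalent to $\SL(L)=-\chi(L)$. In the third case, Bennequin's inequality forces $\rot=0$, so the transverse push-off has $\slk=2g-1$.
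\end{proof}

\section{Transverse links}\label{sec:transverse}

In this last section we prove Theorem~\ref{thm:transverse}. The example is built around a negative annulus which cannot be removed by any isotopy in the complement of the link.

We use the fibration $\pi\colon S^3\to S^2$ of Example~\ref{ex:hopf}. Write $S^2$ as the quotient of $\mathbb R^2$ by integer translations and the map $-\mathrm{id}$. Choose this identification so that the equator is the image of the lines $y\in\frac14+\frac12\mathbb Z$. There are four branch points, two in each hemisphere.

Let $\gamma_1$ be the image of the segment from $(0,0)$ to $(\frac12,\frac32)$, and let $\gamma_2$ be the image of the segment from $(\frac12,0)$ to $(1,\frac32)$. These arcs are disjoint. Each joins branch points in opposite hemispheres and crosses the equator three times. They are separated by the image $\sigma$ of the line $3x-y=\frac14$, which is a simple closed curve crossing the equator six times. Let $N_1$ be the solid torus lying over the disc which is bounded by $\sigma$ and contains $\gamma_1$. Let $\mu\subset\partial N_1$ be a meridian of $N_1$ which is a section over $\sigma$.

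Set $A_i=\pi^{-1}(\gamma_i)$ for $i=1,2$, oriented so that the boundary is positively transverse. Let $A_3$ be a thin ribbon of a Legendrian approximation of $\mu$, disjoint from $A_1$ and $A_2$. Define
\[T=\partial(A_1\cup A_2\cup A_3),\qquad \partial A_i=T_{2i-1}\cup T_{2i}.\]
By \eqref{eq:vertical}, the characteristic foliations on $A_1$ and $A_2$ are non-singular, so these annuli contribute zero to the self-linking number. So does the ribbon $A_3$. Hence $\slk(T)=0$, and $T$ attains the Bennequin bound.

Let $E$ be the complement of the four fibres $T_1,\dots,T_4$. We bound the twisting of $\mu$ in $E$ by a covering argument of the kind used in \cite{Ka1,Gi2}. It relies on Kanda's theorem for the structure
\[\xi_n=\ker\big(\cos(2\pi nz)\,dx-\sin(2\pi nz)\,dy\big)\]
on $\mathbb R^3/\mathbb Z^3$: a Legendrian knot isotopic to the $z$--circle has twisting at most $-n$ relative to the linear framing \cite{Ka1}.

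\begin{lemma}\label{lem:twist}
A Legendrian knot isotopic to $\mu$ in $E$ has twisting at most $-3$ relative to the framing which $\mu$ inherits from $\partial N_1$.
\end{lemma}

\begin{proof}
Pull back the bundle and the contact structure along the branched covering $\mathbb R^2/\langle(1,3)\rangle\to S^2$. The curve $\sigma$ lifts to a core of this open annulus. The equator lifts to six lines, each crossing the core once. The isotopy of $\mu$ takes place in $E$, so it lifts, and its trace lies over a compact subannulus $Z$ with linear boundary. Perturb the pulled-back form invariantly near the branch fibres, away from this trace, to make it contact there.

Trivialise the bundle over $Z$ so that the lift of $\mu$ is horizontal. By Theorem~\ref{thm:inv}(1), we can glue on a second annulus to obtain an invariant contact structure over a torus, with six parallel dividing curves which each meet the core of $Z$ once. The structure $\xi_3$ is invariant in the $x$--direction and has the same dividing set. By Theorem~\ref{thm:inv}(2), we may identify the two structures so that the lift of $\mu$ is isotopic to the $z$--circle with its linear framing. Lifting preserves the twisting, so Kanda's theorem gives the bound.
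\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transverse}]
Suppose that $T$ is transversely isotopic to the closure of a strongly quasipositive braid. By Theorem~\ref{thm:ribbon}(2), it bounds a ribbon $S$, and $\chi(S)=-\slk(T)=0$.

Any two of $T_1,\dots,T_4$ have linking number $\pm1$. The components $T_5$ and $T_6$ have linking number $\pm1$ with $T_1$ and $T_2$, and linking number zero with $T_3$ and $T_4$. Every component thus links some other one, so no component of $S$ is a disc. It follows that $S$ consists of three annuli.

Let $S_1$ be the annulus containing $T_1$. Up to sign, its two boundary components have equal linking numbers with every other component of $T$. Linking with $T_5$ shows that the second boundary component is not $T_3$ or $T_4$. Linking with $T_3$ shows that it is not $T_5$ or $T_6$. Hence $\partial S_1=T_1\cup T_2$.

The exterior of $T_1\cup\dots\cup T_4$ is the product of a four-holed sphere with a circle. In it, $S_1$ is an incompressible annulus joining different boundary tori. Such an annulus is isotopic to a vertical one \cite{Wa}, lying over some arc $\gamma$. Since $S_1$ is disjoint from $T_5$, and $T_5$ projects to a curve homotopic to $\sigma$, the arc $\gamma$ can be isotoped off $\sigma$. It is then isotopic to $\gamma_1$.

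Let $N'$ be a thin standard neighbourhood of the ribbon $S_1$, containing $S_1$ in its interior. We have just shown that $\partial N'$ is isotopic to $\partial N_1$ in $E$, by an isotopy which takes meridians to meridians. But $\partial N'$ is convex with two longitudinal dividing curves, so one of its meridians can be Legendrian realised with twisting $-1$. This contradicts Lemma~\ref{lem:twist}.
\end{proof}

By Theorem~\ref{thm:main}, the link type of $T$ is nevertheless strongly quasipositive. Its strongly quasipositive braids have the same self-linking number as $T$, but they lie in other transverse isotopy classes.

\end{document}
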